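\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsthm}
\newcommand{\bd}{\partial}
\newcommand{\rmv}{\smallsetminus}
\newcommand{\ang}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{convention}{Conventions}

\title{Cutting fiber surfaces along several arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when cutting a fiber surface along any number $k$ of arcs gives another fiber surface. Such a cut is always a composition of generalized Hopf bandings and their inverses in which at most $3k+1$ bands are present at a time, although in general it cannot be made one arc at a time. We also determine when ordinary Hopf plumbings suffice. As a corollary, every fiber surface in $S^3$ with first Betti number $n$ is obtained from a disk by plumbing and deplumbing Hopf annuli, through surfaces with first Betti number at most $3n+6$. No contact geometry is used.
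\end{abstract}

\maketitle

\section{Introduction}

A link in a closed oriented $3$-manifold $M$ is \emph{fibered} if it is the binding of an open book. The pages are called \emph{fiber surfaces}, and the return map on a page is the \emph{monodromy}. Since the monodromy determines the link, one can ask to read three-dimensional operations from it.

Buck, Ishihara, Rathbun and Shimokawa \cite{BIRS} did this for the operation of cutting a fiber surface along one arc $\alpha$. The result is a fiber surface exactly when the intersection number $i_{total}(\alpha)$ of $\alpha$ with its image under the monodromy equals $1$. They named the inverse operation \emph{generalized Hopf banding}. It includes the plumbing of a Hopf annulus. Here we extend their theorem from one arc to arbitrary systems of arcs.

Every fiber surface can be cut down to a disk, so this problem contains that of constructing all fibered links in $S^3$. Harer \cite{Har} conjectured that Hopf plumbing and deplumbing suffice for the latter. Giroux and Goodman \cite{GG} proved this using contact geometry, and showed that two open books of $M$ are so related if and only if their plane fields are homologous. Building on their theorem, Piergallini and Zuddas \cite{PZ} found two moves which relate all open books of $M$. These results give no bound on the intermediate surfaces. Indeed, Baader and Misev \cite{BM} showed that there is no bound in terms of the first Betti number if all plumbings must precede all deplumbings. Finding a more elementary proof of Harer's conjecture is recorded as an open problem in \cite{Kin}. We obtain such a proof, with a linear bound.

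Section \ref{sec:prelim} collects definitions and known results. In Section \ref{sec:cut} we prove the main theorem. Surfaces in its statement are taken up to isotopy fixing $F'$ away from its boundary, so bands may slide over one another.

\begin{thm}\label{thm:main}
Let $F$ be a fiber surface in $M$, and let $F'$ be obtained by cutting $F$ along $k$ disjoint arcs. Then $F'$ is a fiber surface if and only if there is a sequence $F=F_0,F_1,\dots,F_m=F'$ such that:
\begin{enumerate}
\item each $F_j$ is obtained from $F'$ by attaching at most $3k+1$ bands;
\item $F_{j+1}$ is either a generalized Hopf banding of $F_j$, or the result of cutting $F_j$ along an arc $\alpha$ which misses $F'$ and has $i_{total}(\alpha)=1$.
\end{enumerate}
\end{thm}

The bound does not depend on $M$, on the genus of $F$, or on the monodromy. One would prefer a sequence consisting of cuts only. For $k=2$ this is ruled out by the pairs of pants in \cite{BM}. We show that a cut cannot even be factored into cuts along a bounded number of arcs.

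\begin{thm}\label{thm:prime}
Let $k\ge2$, and let $F'$ be a fiber surface with at least $2k$ boundary components. There is a fiber surface $F$, obtained from $F'$ by attaching $k$ bands, such that for $0<j<k$ no cut of $F$ along $j$ disjoint arcs missing $F'$ gives a fiber surface.
\end{thm}

For $k\ge 2$, the best possible bound in Theorem \ref{thm:main} therefore lies between $k+1$ and $3k+1$. We do not determine its exact value.

In Section \ref{sec:hopf} we ask when ordinary Hopf plumbings are enough. The answer involves a relative version $e(F,F')\in H_1(M\rmv F')\cong H_1(F')$ of the obstruction of Giroux and Goodman.

\begin{thm}\label{thm:hopf}
In Theorem \ref{thm:main}, suppose $F'$ is a fiber surface. Then $F$ and $F'$ are related by Hopf plumbings and deplumbings which leave $F'$ intact if and only if $e(F,F')=0$. In that case at most $3k+6$ bands need be attached to $F'$ at any stage.
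\end{thm}

In Section \ref{sec:general} we drop the assumption that one surface contains the other. Recall that two pages of an open book form a Heegaard surface, whose genus is the first Betti number $b_1$ of a page.

\begin{thm}\label{thm:general}
Let $F$ and $G$ be fiber surfaces in $M$, and let $s$ be the least genus of a common stabilization of their Heegaard splittings.
\begin{enumerate}
\item $F$ and $G$ are related by generalized Hopf bandings and their inverses, through surfaces with $b_1\le3s+1$. Every sequence of such moves from $F$ to $G$ contains a surface with $b_1\ge s$.
\item If their plane fields are homologous, they are related by Hopf plumbings and deplumbings, through surfaces with $b_1\le 3s+6$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:harer}
Every fiber surface in $S^3$ with $b_1=n$ is obtained from a disk by Hopf plumbings and deplumbings, through surfaces with $b_1\le3n+6$.
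\end{cor}

\section{Preliminaries}\label{sec:prelim}

\subsection{Surfaces}

Throughout, $M$ is closed, connected and oriented. A \emph{Seifert surface} is a compact, connected, oriented surface in $M$ with non-empty boundary. Bands are always attached compatibly with orientations. We write $N(\cdot)$ for a regular neighborhood and $t_c$ for the right-handed Dehn twist about $c$.

\begin{definition}[see \cite{BIRS}]
Let $\alpha$ be a proper arc in a fiber surface with monodromy $h$, and put $h(\alpha)$ in minimal position with $\alpha$, fixing endpoints. Then $i_{total}(\alpha)$ is the number of interior intersections, plus one if $h(\alpha)$ leaves $\alpha$ on opposite sides at the two ends.

A \emph{generalized Hopf banding} of a Seifert surface attaches a band which runs parallel to the surface along a proper arc with one double point, and overlaps itself there. If the double point is a removable kink, this is a Hopf plumbing.
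\end{definition}

\begin{thm}[\cite{BIRS}]\label{thm:birs}
Let $F$ be obtained from a Seifert surface $F'$ by attaching a band with co-core $\alpha$.
\begin{enumerate}
\item If $F$ is a fiber surface, then $F'$ is one if and only if $i_{total}(\alpha)=1$.
\item If one of $F,F'$ is a fiber surface, then so is the other if and only if $F$ is a generalized Hopf banding of $F'$.
\item In that case the monodromies satisfy $h=(t_a^2t_b^2t_c^{-1})^{\pm1}h'$, where $a,b,c$ bound a pair of pants meeting $\alpha$ in a single arc, which runs from $a$ to $c$.
\end{enumerate}
\end{thm}

Part (3) is the last corollary of \cite{BIRS}. There the pair of pants is a neighborhood of $\alpha\cup h(\alpha)$, which a parallel copy of $\alpha$ crosses once. For a Hopf plumbing, $b$ bounds a disk.

\begin{thm}[\cite{Sta,Gab}]\label{thm:gabai}
A plumbing of two Seifert surfaces is a fiber surface if and only if both summands are fiber surfaces.
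\end{thm}

We recognize Hopf plumbings by the following standard rule \cite{Sta}.

\smallskip
\noindent{\bf (H)} \emph{Suppose $F$ has monodromy $h_1t_c^{\pm1}h_2$, where $h_1,h_2$ are the identity near a proper arc $\alpha$ and $c$ crosses $\alpha$ once. Then cutting along $\alpha$ is a Hopf deplumbing, and the new monodromy is $h_1h_2$.}
\smallskip

Fix a Seifert surface $R$, and let $R_0$ be $R$ with an open collar of its boundary removed.

\begin{definition}
A \emph{marked fiber} is a fiber surface $F$ with an orientation-preserving embedding of $R_0$ in its interior, such that every component of $F\rmv R_0$ meets $\bd F$. Its \emph{height} is $|F|=\chi(R)-\chi(F)$. Thus $F$ is a collared copy of $R_0$ with $|F|$ bands attached.

A \emph{band move} cuts a marked fiber along an arc missing $R_0$ so as to give another marked fiber, or is the inverse of such a cut. It is a \emph{Hopf move} if the cut is a Hopf deplumbing. We write $F\sim_nG$ if $F$ and $G$ are related by band moves and ambient isotopies, through marked fibers of height at most $n$. We write $F\approx_nG$ if Hopf moves suffice.
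\end{definition}

By Theorem \ref{thm:birs}, band moves are exactly the steps allowed in Theorem \ref{thm:main}(2). An isotopy may move the marked subsurface. However, by applying its inverse to the remainder of the sequence, we can always arrange that all terms have the same marked subsurface. If $R$ is a disk, the marking carries no information and $|F|=b_1(F)$.

\subsection{Sutured manifolds}

Cutting $M$ along a Seifert surface gives its \emph{complementary sutured manifold}, which is a product exactly for fiber surfaces. A \emph{product disk} is a proper disk whose boundary crosses the sutures twice. A sutured manifold is a product if and only if its decomposition along a product disk is \cite{Gab}.

\begin{definition}
A \emph{splitting surface} for $R$ with $k$ handles is a Seifert surface $S$ with $S\cap R=\bd S=\bd R$, such that $R\cup S$ divides $M$ into two pieces $C,C'$, each obtained by attaching $k$ $1$-handles to a one-sided neighborhood of $R$. In each piece, the co-cores of the handles form a \emph{disk system}. Their cores, extended to $R$, form a \emph{spine}: this consists of $k$ disjoint arcs, whose endpoints we call \emph{feet}.
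\end{definition}

Thus $S$ is a Heegaard surface of the complementary sutured manifold. Any two spines of $C$ are related by isotopies, during which the feet move in $R$, and by slides of a foot of one arc over another arc. This is dual to the slide equivalence of disk systems \cite[Appendix B]{Bon}. Three slides interchange two arcs, so the same holds for ordered spines.

Suppose $F=R\cup\beta_1\cup\dots\cup\beta_k$ is a fiber surface, where the $\beta_i$ are bands, and let $F^*$ be the opposite page. Then
\[S(F)=F^*\cup\beta_1\cup\dots\cup\beta_k\]
is a splitting surface for $R$ with $k$ handles. Its two pieces are the two halves of the open book.

\begin{thm}[{\cite[Theorem 3.1]{BMG}}]\label{thm:haken}
A Heegaard surface of an irreducible sutured manifold can be isotoped to meet a given product disk in a single arc.
\end{thm}

We need the following consequence, whose analogue for closed surfaces is in \cite{ST}.

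\begin{lem}\label{lem:unique}
If $R$ is a fiber surface, every splitting surface for $R$ with $k$ handles is isotopic, fixing $R$, to the opposite page with $k$ trivial handles added.
\end{lem}

\begin{proof}
Choose arcs cutting $R$ into a disk. They determine product disks in the complement $R\times I$. By Theorem \ref{thm:haken}, the splitting surface can be made to meet the first of these in one arc. An outermost arc argument gives disk systems missing this disk, so decomposing along it gives a splitting of a simpler product, again with $k$ handles. Continuing, we reach a splitting of a ball with one suture. This is standard by Waldhausen's theorem that $S^3$ has only one Heegaard splitting of each genus \cite{Wal}.
\end{proof}

Our source of fiber surfaces is the next lemma. It is a relative form of the description of open books as Heegaard splittings; compare \cite{GG,HKM}.

\begin{lem}\label{lem:basic}
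Let $\Sigma$ be a splitting surface for a Seifert surface $S$, with disk systems on its two sides bounded by $x_1,\dots,x_k$ and $y_1,\dots,y_k$. Let $\gamma=\gamma_1\cup\dots\cup\gamma_j$ be disjoint proper arcs in $\Sigma$, such that $\gamma_i$ crosses $x_i$ once and $y_i$ once and misses the other curves. Put $T=S\cup N(\gamma)$ and $T^*=\overline{\Sigma\rmv N(\gamma)}$, where $N(\gamma)\subset\Sigma$.

Then $T^*$ is a splitting surface for $T$, with disk systems bounded by the $x_i$ and $y_i$ with $i>j$. In particular, if $j=k$, then $T$ and $T^*$ are pages of one open book.
\end{lem}

\begin{proof}
Consider the side of $T\cup T^*=S\cup\Sigma$ on which the $x_i$ bound disks. For $i\le j$, the curve $x_i$ consists of an arc in $T$ and an arc in $T^*$, so it bounds a product disk. Cutting along all $k$ disks leaves $S\times I$. The part of its boundary lying in $T$ is $S$ with two half-bands attached for each $\gamma_i$, and these can be retracted into $S$. So we have a product sutured manifold. Regluing the product disks gives $T\times I$, and regluing the other disks attaches $k-j$ $1$-handles. The other side is the same.
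\end{proof}

\begin{convention}
Maps are composed from right to left, and the monodromy is the return map in the positive normal direction. When holes $1,2,3$ lie at the vertices of a triangle in a disk, $t_I$ denotes the twist about the curve surrounding the convex hull of the holes in $I$. For one of the two cyclic arrangements of the holes, the lantern relation \cite{FM} reads
\[t_{12}t_{23}t_{13}=t_1t_2t_3t_{123}.\]
The twists on the right commute with all the others, so the factors on the left may be permuted cyclically.
\end{convention}

\section{Cutting systems of arcs in fiber surfaces}\label{sec:cut}

To prove Theorem \ref{thm:main}, we enlarge $F$ to a fiber surface containing the whole splitting surface $S(F)$. We then show that, up to band moves, the enlarged surface depends only on $S(F)$.

\subsection{Threadings}

Let $S$ be a splitting surface for $R$ with $k$ handles and with pieces $C,C'$. Fix distinct points $r_1,\dots,r_k$ in the interior of the collar $R\rmv R_0$.

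\begin{definition}
Let $u\subset C$ and $v\subset C'$ be ordered spines such that $u_i$ runs from $p_i\in\bd R$ to $r_i$, and $v_i$ runs from $r_i$ to $q_i\in\bd R$, all these points being distinct. (A foot on $\bd R$ means a foot very near $\bd R$, joined to it by a short segment.) A \emph{threading} $T(u,v)$ is obtained from $S$ by attaching bands $\tau_i$ with cores $u_i\cup v_i$ and with any twisting.
\end{definition}

These bands resemble those which Kobayashi attaches to pre-fiber surfaces \cite{Kob}. Note that $\chi(T(u,v))=\chi(R)-3k$. The manifold $C\rmv N(u)$ is a product between $S$ and the surface $R$ tubed along $u$. Projecting across it gives a copy $R_u\subset S$ of $R_0$. Likewise $v$ gives a copy $R_v\subset S$.

\begin{lem}\label{lem:thread}
Every threading is a fiber surface. Its markings by $R_u$ and by $R_v$ give isotopic marked fibers.
\end{lem}

\begin{proof}
Move the foot of $v_i$ from $r_i$ to a nearby point $r_i'$, and let $\Sigma$ be $R$ tubed along both $u$ and $v$. The sides of $S\cup\Sigma$ are $(C\rmv N(u))\cup N(v)$ and $(C'\rmv N(v))\cup N(u)$. Each is $S\times I$ with $k$ $1$-handles attached. So $\Sigma$ is a splitting surface for $S$, whose disk systems are the meridian disks of $N(v)$ and of $N(u)$.

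Let $\gamma_i\subset\Sigma$ run from $\bd R$ over the tube of $u_i$, along a short segment to $r_i'$, and over the tube of $v_i$ to $\bd R$. By making $\gamma_i$ wind around a tube, we can give $N(\gamma_i)$ the twisting of $\tau_i$. Then $T=S\cup N(\gamma)$ is the given threading, and Lemma \ref{lem:basic} shows that it is a fiber surface.

The page $T^*$ contains $R_0$. Over $R_0$, the product structures in the proof of Lemma \ref{lem:basic} are those of $C\rmv N(u)$ and $C'\rmv N(v)$. So turning the pages carries $(T^*,R_0)$ to $(T,R_u)$ in one direction, and to $(T,R_v)$ in the other.
\end{proof}

\begin{lem}\label{lem:connect}
Any two threadings $T,\widetilde T$ of $S$ with the same points $r_i$ satisfy $T\sim_{3k+1}\widetilde T$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:thread} and symmetry, it suffices to change $u$ and the twisting while keeping $v$ and the marking $R_v$ fixed. We use $\Sigma$ and $\gamma$ from the previous proof.

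Let $\gamma'$ be a proper arc in $\Sigma$ disjoint from $\gamma$, and let $\tau'$ be the band $N(\gamma')\subset\Sigma$ with one full twist of either sign. Since $\gamma'$ lies in the page $T^*$, the surface $T\cup\tau'$ is a Hopf plumbing on $T$. It is thus a marked fiber of height $3k+1$. If deleting $\tau_i$ from it leaves a threading, then that deletion is a band move by Lemma \ref{lem:thread}. We call this pair of moves a \emph{replacement}.

Taking $\gamma'$ parallel to $\gamma_i$ changes the twisting of $\tau_i$ by $\pm1$, so from now on we ignore twisting. The following three changes of $u$ are also replacements. In each, the paths in $R$ avoid the other feet, and $\gamma'$ crosses each tube it uses in the strip complementary to $\gamma$.

\begin{enumerate}
\item[(a)] \emph{Drag the foot $p_i$ along an embedded proper arc $\omega$ in $R$.} Here $\gamma'$ follows $\omega$ backwards to the tube of $u_i$, and then runs parallel to $\gamma_i$.

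\item[(b)] \emph{Exchange the roles of the feet of $u_i$.} Choose embedded arcs $\omega_1$ from $p_i$ to $r_i$ and $\omega_2$ from $r_i$ to $\bd R$, meeting only at $r_i$, and drag one foot along each. Place $r_i'$ on $\omega_1$. Here $\gamma'$ follows $\omega_2$ backwards, crosses the tube of $u_i$ backwards, follows $\omega_1$ to the tube of $v_i$, and then runs parallel to $\gamma_i$.

\item[(c)] \emph{If $p_i$ is next to $p_j$, slide it over $u_j$, and then drag it from near $r_j$ to $\bd R$ along an embedded arc.} Here $\gamma'$ follows this route backwards, using the tube of $u_j$, and then runs parallel to $\gamma_i$.
\end{enumerate}

We claim that (a) and (b) realize every isotopy between two spines whose feet are placed as in the definition of a threading. Up to isotopy fixing the feet, the outcome of an isotopy depends only on the homotopy class of the path it defines in the configuration space of the $2k$ labelled feet in the interior of $R$. Moves (a) and (b) connect any two permitted configurations, so we may assume that this path is a loop. By the Birman exact sequence and induction, the pure braid group is generated by loops in which only one foot $z$ moves.

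Suppose first that $z$ is one of the $p_i$. Regard the $p_j$ as lying on curves $\bd'$ parallel to $\bd R$. The loop of $z$ is homotopic to a product of embedded arcs on the inner side of $\bd'$ and short arcs passing between another foot $p_j$ and $\bd R$. An arc of the first kind is a move (a). An arc of the second kind has the same effect as moving $p_j$ past $z$ on the inner side and then shifting both along $\bd'$. These are again moves (a).

If $z$ is at $r_i$, we conjugate by a move (b). The loops in which only $z$ moves form the kernel of the map forgetting $z$, so conjugation takes them to loops of the kind just treated. This proves the claim.

Finally, a slide of $u_i$ over $u_j$ is determined up to isotopy by an arc in $R$ joining a foot of $u_i$ to a foot of $u_j$. After an isotopy, these feet are $p_i$ and $p_j$ and the arc is a short one along the boundary. The slide is then a move (c). Since isotopies and slides relate all ordered spines, the lemma follows.
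\end{proof}

\begin{lem}\label{lem:start}
Let $F=R\cup\beta_1\cup\dots\cup\beta_k$ be a fiber surface, and let $r_i$ lie next to one end of $\beta_i$. Then $F\sim_{3k}T$ for some threading $T$ of $S(F)$.
\end{lem}

\begin{proof}
Take $\beta_i$ to be a thin neighborhood of its co-core $\alpha_i$. Extend the core of $\beta_i$ to $r_i$, and push it into $C$ and into $C'$ to obtain $u_i$ and $v_i$, separating the ends $p_i$ and $q_i$ slightly. In $S(F)$, the rectangle $\beta_i$ is a band with core $\alpha_i$ attached to $F^*$. The band $\tau_i$ starts on one edge of it, makes a single helical turn around it, and ends on the same edge.

The disks $\alpha_i\times I\subset C$ have disjoint ball neighborhoods, each containing $\beta_i\cup\tau_i$ and meeting $F^*$ in a rectangle. These balls express $T=T(u,v)$ as the result of plumbing surfaces $Q_1,\dots,Q_k\subset S^3$ onto $F^*$, where $Q_i$ is the union of the rectangle, $\beta_i$ and $\tau_i$. Cutting $Q_i$ across $\beta_i$, between the ends of $\tau_i$, leaves an unknotted annulus $A_i$ containing the rectangle and $\tau_i$. Choose the twisting of $\tau_i$ so that $A_i$ is a Hopf annulus.

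By Lemma \ref{lem:thread} and Theorem \ref{thm:gabai}, each $Q_i$ is a fiber surface. Now plumb $A_1,\dots,A_k$ onto $F^*$ one at a time, and then enlarge each $A_i$ to $Q_i$ in turn. Every step adds one band, and every stage is a fiber surface by Theorem \ref{thm:gabai}. All stages contain $R_u\subset F^*$, and $(F^*,R_u)$ is isotopic to $(F,R_0)$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{prop}\label{prop:band}
Let $F$ and $G$ be fiber surfaces, each obtained from $R$ by attaching $k$ bands. Suppose that for each $i$ some component of $\bd R$ meets the $i$th band of both. If $S(F)$ and $S(G)$ are isotopic fixing $R$, then $F\sim_{3k+1}G$.
\end{prop}

\begin{proof}
We may assume $S(F)=S(G)=S$. Lemma \ref{lem:start} joins $F$ and $G$ to threadings of $S$ whose $i$th points $r_i$ lie in the same component of $R\rmv R_0$. An isotopy fixing $S$ and $R_0$ makes these points coincide. Now apply Lemma \ref{lem:connect}.
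\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the sequence exists, Theorem \ref{thm:birs} shows inductively that every $F_j$ is a fiber surface.

Conversely, suppose $R=F'$ is a fiber surface. Let $G$ be the boundary connected sum of $R$ with $k$ Hopf annuli, the $i$th being attached to a component of $\bd R$ which meets the $i$th band of $F$. By Lemma \ref{lem:unique} and Proposition \ref{prop:band}, $F\sim_{3k+1}G$, and clearly $G\sim_kF'$. Arrange that all terms of the resulting sequence contain the same $R_0$. The last term has height $0$, so it is isotopic to $F'$ fixing $R_0$. By Theorem \ref{thm:birs}, each step has the required form.
\end{proof}

\subsection{Cuts with no intermediate fiber surface}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
Let $R=F'$, and let $\Sigma$ be the opposite page with $k$ trivial handles added. Index the boundaries of its disk systems modulo $k$, so that $x_i$ meets $y_{i-1}$ once and there are no other intersections. Cutting $\Sigma$ along all these curves gives a copy of $R$ with $k$ square holes. The sides of the $i$th hole are alternately copies of $x_i$ and $y_{i-1}$.

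Arrange the holes around a small circle. Along this circle, join an $x_i$-side of the $i$th hole to a $y_i$-side of the next hole, in such a way that the two unused sides of each hole face outwards. Join the $2k$ unused sides by disjoint arcs to $2k$ different components of $\bd R$. In $\Sigma$ these pieces form disjoint arcs $\gamma_1,\dots,\gamma_k$ as in Lemma \ref{lem:basic}. Hence $F=R\cup N(\gamma)$ is a fiber surface.

The surface $F\rmv R_0$ consists of $k$ pairs of pants and possibly some annuli, each with one boundary circle on $\bd F$. So a proper arc of $F$ missing $R_0$ either cuts off a disk or is parallel to the co-core of one of the bands. Suppose that cutting along $j$ such arcs leaves a connected surface. That surface is then isotopic to $F_J=R\cup\bigcup_{i\notin J}N(\gamma_i)$ for some set $J$ of $j$ indices.

By Lemma \ref{lem:basic}, the intersection matrix $(x_i\cdot y_l)_{i,l\in J}$ presents the first homology of the complementary sutured manifold of $F_J$ relative to one copy of $F_J$. If $0<j<k$, there is an $i\in J$ with $i-1\notin J$, and the corresponding row is zero. So this group is non-zero, and the sutured manifold is not a product.
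\end{proof}

\section{Characterization of cuts realized by Hopf plumbing}\label{sec:hopf}

In this section all marked fibers contain $R_0$ itself, and all isotopies fix $R_0$. We show that Hopf moves can imitate any sequence of band moves, with an error which is stored in two extra holes of the page.

\subsection{The obstruction}

For a fiber surface $F$, let $X_F$ be a vector field positively transverse to the interiors of the pages and positively tangent to the binding. Such fields form a convex set.

\begin{definition}
For marked fibers $F$ and $G$, the fields $X_F$ and $X_G$ generically point in opposite directions along a closed oriented $1$-manifold, which misses $R_0$. Its homology class is $e(F,G)\in H_1(M\rmv R_0)$.
\end{definition}

This is the usual first obstruction to a homotopy between the fields, so $e(F,G)+e(G,G')=e(F,G')$. When $R$ is a disk, its vanishing says that the plane fields are homologous in the sense of \cite{GG}.

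As in \cite{GG}, $e(F,G)=0$ if $F$ and $G$ differ by a Hopf move. Indeed, plumbing changes the open book only in a ball around an arc in a page. Taking the arc in the opposite page, we make this ball miss $R_0$.

\subsection{Pairs of holes}

Let $P$ be a disk $D$ with two holes, labelled $+$ and $-$, and put $\rho=t_+t_-^{-1}$. Let $F$ be a marked fiber whose monodromy $h$ is the identity on a collar $U$ of $\bd F$ missing $R_0$. Place one copy $D_1$ of $D$, or two disjoint copies $D_1,D_2$, in the interior of $U$.

\begin{definition}
A \emph{decoration} of $F$ is a map $g=\kappa h$, where $\kappa$ is isotopic to the identity relative to $\bd F$ and permutes the $D_i$, respecting their identifications with $D$. The paths traced by the centers of the disks during this isotopy define a class $\bar\kappa\in H_1(F)$.

If $g$ preserves each disk, $[g]$ denotes the open book obtained by replacing each $D_i$ with $P$ and composing $g$ with $\rho$ on each copy of $P$.
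\end{definition}

This is an open book on $M$. Each $D_i$ sweeps out a solid torus $D\times S^1$, on which the fibration is the second coordinate $\theta$. Let $\varphi$ be a circle-valued function on $D$ minus two points, which vanishes near $\bd D$ and equals the polar angle near one point and its negative near the other. Replace $\theta$ by $\theta+\varphi$. The new pages are graphs over the twice punctured disk. To fix their boundaries, the flow of $\bd_\theta$ must be corrected by one full turn at each puncture, in opposite directions. This produces $\rho$. The construction is an open book version of a Lutz twist; see \cite{OP,Con} for related ones.

If $g$ is the identity near $D_i$ and near an arc joining $D_i$ to $\bd F$, we call $D_i$ \emph{trivial}. By (H), two deplumbings then remove its holes.

We also define $[g]$ when $g$ exchanges two disks. Put $\nu=1$ in this case, and $\nu=0$ if $g$ preserves both. Take the double cover of $P$ with holonomy $\nu\in\mathbb Z/2$ around each hole. It is trivial over $\bd D$, so we can glue it in place of $D_1\cup D_2$. Let $\hat g$ equal $g$ outside the cover and the $\nu$th power of the deck transformation on it. Let $\tilde\rho$ be the lift of $\rho$ which is the identity over $\bd D$, extended by the identity. Then $\tilde\rho\hat g$ fixes the boundary pointwise, and we take it as the monodromy of $[g]$. For $\nu=0$ this agrees with the earlier definition. In all cases each disk adds $2$ to the height.

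\begin{rem}\label{rem:abstract}
We may compute with abstract open books, provided that all identifications of pages fix $F\rmv U$. Such an identification between two open books of $M$ gives a homeomorphism of $M$ fixing $F\rmv U$. The complement of this surface is a handlebody, so the homeomorphism is isotopic to the identity fixing $F\rmv U$, and hence fixing $R_0$.
\end{rem}

Part (1) of the next lemma is a Stallings twist of a kind known to be realizable by Hopf moves \cite{MM,Yam}. Part (2) uses the principle that Markov moves lift to Hopf plumbings in branched covers \cite{MoM}.

\begin{lem}\label{lem:local}
Each of the following changes of $[g]$ is realized by one Hopf plumbing and one Hopf deplumbing:
\begin{enumerate}
\item replacing $g$ by $t_{\bd D_i}g$, if $g$ preserves each disk;
\item replacing $g$ by $\sigma_Eg$, where $E$ is any disk in the interior of $F$ containing $D_1\cup D_2$, and $\sigma_E$ is a half twist in $E$ exchanging them.
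\end{enumerate}
\end{lem}

\begin{proof}
(1) Put three holes in $D_i$. The lantern relation gives
\[t_{12}\,t_{23}\,t_3^{-1}=t_{13}^{-1}\,t_1\,t_2\,t_{\bd D_i}.\]
On the left, the segment from hole $1$ to hole $2$ meets only the curve of $t_{23}$, and meets it once. Deplumbing there leaves $t_{12}t_3^{-1}=\rho$. On the right, the segment from hole $1$ to hole $3$ meets only the curve of $t_1$. Deplumbing there leaves $t_2t_{13}^{-1}t_{\bd D_i}=\rho\,t_{\bd D_i}$.

(2) Let $D'\supset D$ be a larger disk. Regard $E\rmv(D_1\cup D_2)$ as the double cover of the annulus $D'\rmv D$ branched at one point $z_1$. The map $L=t_{\bd D'}t_{\bd D}^{-1}$ lifts to a half twist, which we take as $\sigma_E$.

Add a second branch point $z_2\in P$, forming a triangle with the holes, and let $\ell_\pm$ be the side joining $z_2$ to the hole $\pm$. Form a surface $Y$ by replacing $D_1\cup D_2$ with the double cover of $P$ branched at $z_2$, with holonomy $\nu+1$ around $+$ and $\nu$ around $-$. The preimage of $\ell_\pm$ is a proper arc $\alpha_\pm$ in $Y$. Cutting along $\ell_\pm$ adds $1$ to the holonomy around the hole $\pm$. So cutting $Y$ along $\alpha_+$ gives the page of $[g]$, and cutting along $\alpha_-$ gives the page of $[\sigma_Eg]$.

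Let $d_\pm$ surround the hole $\pm$ together with $\ell_\pm$, and let $d$ surround the two holes and the third side. Put
\[\rho_+=t_{d_+}t_-^{-1},\qquad \rho_-=t_+t_{d_-}^{-1},\qquad L'=t_{\bd D}t_d^{-1}.\]
Cutting along $\ell_\pm$ turns $\rho_\pm$ into $\rho$. Arrange the triangle so that the lantern relation reads $t_dt_{d_+}t_{d_-}=t_{\bd D}t_+t_-$. Then $\rho_+=L'\rho_-$.

Let $\ell$ be an arc from $z_2$ to $z_1$ which lies outside the triangle, misses $d$, and crosses $\bd D$ once. Let $\sigma$ be the positive half twist along $\ell$. The lantern relation for $d,z_2,z_1$ in $D'$ is the familiar braid identity $L=\sigma L'\sigma$. Since $L$ commutes with $\rho_-$, we obtain
\[\sigma\rho_+=L\sigma^{-1}\rho_-=(L\sigma^{-1}L^{-1})\,\rho_-\,L.\]
Lift each factor so that it is the identity outside $E$, and compose on the right with $\hat g$, defined on $Y$ by the same rule as before. Half twists lift to Dehn twists, so
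\[t_m\cdot(\tilde\rho_+\,\hat g)=t_{m'}^{-1}\cdot(\tilde\rho_-\,\widehat{\sigma_Eg}),\]
where $m$ and $m'$ are the preimages of $\ell$ and $L(\ell)$. The curve $m$ crosses $\alpha_+$ once, and $m'$ crosses $\alpha_-$ once.

The holonomies around $d_+$ and $d_-$ are $\nu$ and $\nu+1$. Hence the deck transformations cancel over the insides of these curves, and the bracketed maps are the identity near $\alpha_+$ and $\alpha_-$ respectively. After cutting, they are the monodromies of $[g]$ and $[\sigma_Eg]$. Now apply (H).
\end{proof}

Let $\iota\colon H_1(F)\to H_1(M\rmv R_0)$ be given by pushing cycles off the negative side of $F$. Up to homotopy, $M\rmv R_0$ is obtained from $M\rmv F\simeq F$ by attaching one $2$-cell for each band of $F$. Hence $\iota$ is onto, and its kernel is generated by the classes $\alpha-h(\alpha)$, where $\alpha$ runs over the co-cores of the bands.

\begin{lem}\label{lem:homology}
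Up to $\approx_{|F|+5}$, the open book $[\kappa h]$ depends only on $\iota(\bar\kappa)$. Writing $F\ang\xi$ for $[\kappa h]$ when $\bar\kappa=\xi$, we have $F\ang0\approx_{|F|+5}F$ and $e(F\ang\xi,F)=\pm\iota(\xi)$.
\end{lem}

\begin{proof}
First fix two disks. The maps $\kappa$ form the framed two-string braid group of $F$. The kernel of $\kappa\mapsto\bar\kappa$ is generated by the $t_{\bd D_i}$ and the half twists. Indeed, restoring the diagonal to the unordered configuration space kills the half twists and gives the symmetric square of $F$, whose fundamental group is $H_1(F)$. By Lemma \ref{lem:local}, these generators preserve the class of $[g]$. (To apply $t_{\bd D_i}$ when $g$ exchanges the disks, first apply a half twist, then part (1), and then undo the half twist.) So for these two disks the class depends only on $\bar\kappa$.

Any value of $\bar\kappa$ can be realized with either one of the two disks trivial. Conversely, a trivial disk can be added to any decoration with one disk. So the class is also independent of the number and positions of the disks.

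Now take one disk, near an end of a co-core $\alpha$. Let $f$ drag it along $\alpha$ to the other end. This is realized by an isotopy of $M$ which preserves the pages and fixes $R_0$. It replaces $\kappa h$ by
\[f\kappa hf^{-1}=\bigl(f\,\kappa\,(hf^{-1}h^{-1})\bigr)h,\]
and so adds $\alpha-h(\alpha)$ to $\bar\kappa$. This proves the first assertion. Taking $\kappa$ to be the identity gives $F\ang0\approx_{|F|+5}F$.

To compute $e$, use one disk, and take $X_F=\bd_\theta$ on $D\times S^1$. This field is positively transverse to the new pages. It is positively tangent to one new binding circle and negatively tangent to the other, say $K$. In polar coordinates $(r,\psi)$ around $K$, the new fibration is $\theta-\psi$. For small $\varepsilon$, replace $\bd_\theta$ on $r\le\varepsilon$ by
\[-\cos(\pi r/\varepsilon)\,\bd_\theta-r^{-1}\sin(\pi r/\varepsilon)\,\bd_\psi.\]
This gives a field $X_{F\ang\xi}$ which is opposite to $X_F$ exactly along $K$, and transversely so. Up to sign and a meridian of $\bd F$, the circle $K$ is homologous to the negative push-off of $\xi$. That meridian bounds a disk missing $R_0$, so $[K]=\pm\iota(\xi)$.
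\end{proof}

\subsection{Absorbing a generalized Hopf band}

\begin{lem}\label{lem:absorb}
Let $F^+$ be a generalized Hopf banding of $F$. There is $\xi_0\in H_1(F)$ such that $F^+\ang\xi\approx_{|F^+|+5}F\ang{\xi+\xi_0}$ for all $\xi\in H_1(F)$.
\end{lem}

\begin{proof}
Let $\alpha$ be the co-core of the new band. Represent $\xi$ by a map $\kappa$ supported in $F$, using one disk $D_1$ which misses the pair of pants of Theorem \ref{thm:birs}(3). After replacing this pair of pants by its image under $\kappa$, the monodromy of $F^+\ang\xi$ is $wf$. Here $f=\rho\kappa h$ is the monodromy of $F\ang\xi$, and $w=(t_a^2t_b^2t_c^{-1})^\epsilon$ with $\epsilon=\pm1$. The curve $c$ is the band sum of $a$ and $b$ along an arc $\zeta$ in $F$.

We first trade the band for a hole. Attach a $1$-handle to the page, with co-core $\alpha'$, whose ends lie just on either side of one end of the band. Let $a'$ consist of its core and a short arc in $F$ around that end of the band. Then $a'$ crosses $a$ once and misses $b$ and $\alpha$. Slide the endpoint of $\zeta$ along $a\cap F$ to the point $a\cap a'$. Let $c'$ be the band sum of $a'$ and $b$ along $\zeta$, and put $w'=(t_{a'}^2t_b^2t_{c'}^{-1})^\epsilon$.

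Near the crossing, picture $a$ and $a'$ as the horizontal and vertical axes, and $b$, pulled in along $\zeta$, as a puncture at $(1,1)$. Then $c$ and $c'$ are the horizontal and vertical lines through $(2,2)$. Choose $\delta=\pm1$ so that $t_{a'}^\delta(a)=t_a^{-\delta}(a')$ is the smoothing of $a\cup a'$ which merges the second and fourth quadrants. The same smoothing applied to $c\cup a'$ and to $a\cup c'$ gives isotopic curves, since in both the puncture lies between the two strands. So $t_{a'}^\delta(c)=t_a^{-\delta}(c')$. Thus $t_a^\delta t_{a'}^\delta$ takes $(a,b,c)$ to $(a',b,c')$, and
\[t_a^\delta\,t_{a'}^\delta\,t_a^{-\delta}\,w\,f=t_{a'}^{-\delta}\,w'\,t_a^\delta\,t_{a'}^\delta\,f.\]
By (H), the left side deplumbs along $\alpha'$ to $wf$, and the right side deplumbs along $\alpha$ to $w'f$.

After the latter deplumbing, the page is that of $F\ang\xi$ with one more hole next to the boundary. This hole is surrounded by $a'$; call it hole $1$. Make a hole $2$ beside it, and regard $b$ as the boundary of a third hole, reached along $\zeta$. Then $t_{c'}=t_{1b}$. With hole $2$ on the appropriate side, the lantern relation is $t_{12}t_{1b}t_{2b}=t_1t_2t_bt_{12b}$, so
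\[t_{2b}^{-1}\,(t_1^2t_b^2t_{1b}^{-1})=(t_1t_2^{-1})\,(t_{12}t_bt_{12b}^{-1}).\]
Raise both sides to the power $\epsilon$ and compose with $f$. The left side is a Hopf plumbing on $w'f$, by (H) applied to the short arc from hole $2$ to the boundary. The right side is the monodromy of $[\kappa_0\kappa h]$, where $D_2$ is the disk containing holes $1$ and $2$, and $\kappa_0=(t_{12}t_bt_{12b}^{-1})^\epsilon$ pushes $D_2$ once around $b$.

Put $\xi_0=\bar\kappa_0=\pm[b]$. This class is independent of $\xi$, because $\kappa$ is isotopic to the identity. The moves above have height at most $|F^+|+3$, and Lemma \ref{lem:homology} covers the choice of representatives.
\end{proof}

\begin{prop}\label{prop:hopf}
Suppose $F$ and $G$ are joined by band moves through marked fibers containing $R_0$, of height at most $n$. If $e(F,G)=0$, then $F\approx_{n+5}G$.
\end{prop}

\begin{proof}
In the situation of Lemma \ref{lem:absorb}, the subgroup $H_1(F)\subset H_1(F^+)$ already maps onto $H_1(M\rmv R_0)$. By Lemma \ref{lem:homology}, every $F^+\ang{\xi'}$ is therefore equivalent to some $F^+\ang\xi$ with $\xi\in H_1(F)$. So Lemma \ref{lem:absorb} lets us follow a band move in either direction.

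Starting from $F\approx_{n+5}F\ang0$, we obtain $F\approx_{n+5}G\ang\xi$ for some $\xi\in H_1(G)$. Hopf moves preserve $e$, so $\pm\iota(\xi)=e(G\ang\xi,G)=e(F,G)=0$. Lemma \ref{lem:homology} now gives $G\ang\xi\approx_{n+5}G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
Take $R=F'$. Hopf moves preserve $e$, so the condition is necessary. If it holds, apply Proposition \ref{prop:hopf}, with $n=3k+1$, to the sequence given by Theorem \ref{thm:main}.
\end{proof}

\begin{rem}
By Lemma \ref{lem:homology}, the surfaces $F'\ang\xi$ realize every value of $e$. So Theorem \ref{thm:main} needs generalized Hopf bandings whenever $F'$ is not a disk.
\end{rem}

\section{Band moves between arbitrary fiber surfaces}\label{sec:general}

We now take $R$ to be a disk, so that the height is $b_1$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Lemma \ref{lem:unique} with $k=1$, a generalized Hopf banding stabilizes the Heegaard splitting of a fiber surface once. So if a sequence of band moves has $b_1\le n$ throughout, the splittings of all its terms become isotopic when stabilized to genus $n$. This gives the lower bound in (1).

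For the upper bounds, plumb Hopf annuli onto $F$ and $G$ until both have $b_1=s$. After an isotopy, their Heegaard surfaces coincide. Replacing $G$ by its opposite page if necessary, we may assume that the same handlebody lies on the positive side of both. Each of $F$ and $G$ is a disk with $s$ bands attached. An isotopy preserving the Heegaard surface makes the two disks equal to one disk $R$. Then $S(F)=S(G)$, and Proposition \ref{prop:band} gives (1). If the plane fields are homologous, then $e(F,G)=0$ in $H_1(M\rmv R_0)=H_1(M)$, and this is unaffected by isotopy. Proposition \ref{prop:hopf} gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:harer}]
Cut the surface along $n$ arcs to a disk $F'$. A disk in $S^3$ is a fiber surface, and $H_1(S^3\rmv F')=0$. Apply Theorem \ref{thm:hopf}.
\end{proof}

\begin{rem}
For a disk, Lemma \ref{lem:unique} is just Waldhausen's theorem, so Corollary \ref{cor:harer} does not depend on Theorem \ref{thm:haken}.
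\end{rem}

\end{document}
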